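# Analytic torsion and the Poincaré–Reidemeister metric on PL manifolds and Witt spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Farber defined the Poincaré–Reidemeister metric for every flat bundle on a closed oriented odd-dimensional PL manifold. He proved that it equals the Ray–Singer metric when the manifold and all metrics are smooth. We prove the equality on all such PL manifolds, smoothable or not, and on all oriented odd-dimensional Witt spaces, with singularities of any depth. The flat bundle is arbitrary and the metrics are piecewise smooth. Both sides are normalized by the trivial bundle of the same rank, and we show that this normalization is necessary. We also prove a comparison formula for pseudomanifolds of every dimension and, for unitary bundles, for measurable Riemannian metrics.

## 1. Introduction

### 1.1. Known results

On closed smooth manifolds, analytic and Reidemeister torsion agree for unitary flat bundles (Cheeger [C1], Müller [M1]). In odd dimensions they also agree for unimodular bundles (Müller [M2]). Bismut and Zhang [BZ] treated arbitrary flat bundles. Farber [F1, Theorem 6.2] deduced that in odd dimensions the Ray–Singer metric equals his combinatorial Poincaré–Reidemeister metric. Later smooth results include the sign refinement of Farber and Turaev [FT], the case of smooth boundary (Brüning and Ma [BM]), and Mickler's recent extension of Farber's theorem to flat superconnections [Mi].

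Dar [D] posed the comparison problem for singular spaces. Comparison theorems are known in the following cases:

- isolated conical singularities (Ludwig [Lu], Hartmann and Spreafico [HS]);
- wedge singularities of depth one, for unimodular bundles that are acyclic on the links, under parity and spectral gap conditions (Albin, Rochon and Sher [ARS]);
- a wedge singularity along an embedded submanifold (Hartmann and Vertman [HV]);
- global finite quotients, through the equivariant theorems [LR, Lü].

I know of no earlier comparison theorem for general singularities of depth greater than one, or for arbitrary flat bundles on non-smoothable PL manifolds. This paper provides both.

### 1.2. Setting

A *pseudomanifold* $X=|K|$ is a finite simplicial complex of pure dimension $n\ge1$ in which every $(n-1)$-simplex lies in at most two $n$-simplices. It is *closed* if each lies in exactly two. Let $X^\circ$ be the union of the open $n$-simplices and of the open $(n-1)$-simplices that lie in two of them. The equilateral metric makes $X^\circ$ a smooth flat manifold. An orientation of $X$ means an orientation of $X^\circ$.

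A *Witt space* is a closed pseudomanifold in which every link of even dimension $2j>0$ has vanishing middle-perversity group $IH_j(\,\cdot\,;\mathbb Q)$. Closed PL manifolds are Witt spaces.

Let $E$ be a flat complex vector bundle of rank $m$ on $X$. Real bundles are handled by complexification. A *piecewise smooth* Riemannian metric $g$ is a smooth metric on each closed simplex, compatible with restriction to faces. A *piecewise smooth* Hermitian metric $h$ on $E$ is continuous, and smooth on each closed simplex.

For $U\subset X$ open, let $\mathcal L(U;E)$ be the space of $E$-valued $L^2$ forms on $U\cap X^\circ$. We give $d$ its maximal domain, consisting of the forms whose distributional differential is in $L^2$. The cohomology is $H(U;E)$. We omit $E$ for the trivial line bundle $\mathbb C$ with its standard metric. The open star of $\sigma\in K$ is $U_\sigma$. Note that $\mathcal L(U_\sigma;E)$ is also the complex of the closed star, which is a pseudomanifold.

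We use the following standard facts [C2, Y, T, GM].

**(L1)** The complex is invariant under bi-Lipschitz homeomorphisms and under deletion of subpolyhedra of codimension at least two. Its domain is preserved by multiplication by bounded forms with bounded differential. Examples are Lipschitz functions and piecewise smooth forms compatible on faces.

**(L2)** Suppose the maximal complex of a Riemannian $(n-1)$-manifold $Y$ has finite-dimensional cohomology. Then that of the finite metric cone on $Y$ has cohomology $H^q(Y)$ for $q<n/2$, and zero otherwise.

**(L3)** On a PL manifold, the sheaf of locally $L^2$ forms with locally $L^2$ differential is a fine resolution of $E$. On a closed pseudomanifold it represents the upper middle intersection complex with coefficients in $E$. In both cases $\mathcal L(X;E)$ and $\mathcal L(U_\sigma;E)$ compute its hypercohomology over $X$ and $U_\sigma$.

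**(L4)** On an oriented Witt space the minimal and maximal extensions of $d$ coincide, and $\int a\wedge b$ induces Poincaré duality in intersection cohomology.

The versions with coefficients follow from the untwisted ones because $E$ is locally trivial on $X$.

**The combinatorial side.** Write $\det H=\bigotimes_q(\det H^q)^{(-1)^q}$. As in [F1], isomorphisms of lines are taken up to sign. Put $\epsilon_\sigma=(-1)^{\dim\sigma}$. The Mayer–Vietoris spectral sequence of the cover by open vertex stars gives
$$\det H(X;E)\cong\bigotimes_{\sigma\in K}\det H(U_\sigma;E)^{\epsilon_\sigma}.\tag{1}$$
It is made explicit in §2 and involves no metric.

Let $E_\sigma$ be the space of parallel sections over $U_\sigma$, and let $\chi_\sigma$ be the Euler characteristic of $H(U_\sigma)$. Since $H(U_\sigma;E)=H(U_\sigma)\otimes E_\sigma$, (1) gives an isomorphism of the *reduced determinant line*
$$\lambda(E):=\det H(X;E)\otimes\det H(X)^{-m}\ \cong\ \bigotimes_\sigma(\det E_\sigma)^{\epsilon_\sigma\chi_\sigma}.\tag{2}$$

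Hermitian metrics $h_\sigma$ on the spaces $E_\sigma$ therefore define a norm $\|\cdot\|_{R,(h_\sigma)}$ on $\lambda(E)$. If all $h_\sigma$ induce one given parallel metric on $\det E$, this is the *reduced Reidemeister metric* $\|\cdot\|_R$.

For any $E$, dual choices $h_\sigma,h_\sigma^*$ give a norm $\langle\cdot\rangle$ on $\lambda(E)\otimes\lambda(E^*)$ that is independent of the choices. On an oriented odd-dimensional Witt space, Poincaré duality for $E$ and $\mathbb C$ gives $\mathcal D:\lambda(E)\to\lambda(E^*)$. Following Farber, put
$$\|x\|_{PR}^2=\langle x\otimes\mathcal Dx\rangle .$$
On a PL manifold, $\chi_\sigma=1$ and (1) is the usual isomorphism $\det H(X;E)\cong\det C^*(K;E)$. Our norm is then Farber's metric for $E$ divided by the $m$-th power of his metric for $\mathbb C$.

**The analytic side.** Let $\Delta_q$ be the Laplacians of $\mathcal L(X;E)$. By Lemma 2 below, the sum over nonzero eigenvalues
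$$Z_E(z)=\sum_q(-1)^qq\operatorname{Tr}'\Delta_q^{-z}$$
converges for $\operatorname{Re}z>n/2$. Put $\widetilde Z=Z_E-mZ_{\mathbb C}$. Once $\widetilde Z$ has been continued to $z=0$, the *reduced Ray–Singer metric* on $\lambda(E)$ is
$$\|x\|_{RS}^2=|x|_{L^2}^2\exp(-\widetilde Z'(0)),$$
where $|\cdot|_{L^2}$ is induced by harmonic forms.

### 1.3. Results

**Theorem A.** *Let $X$ be an oriented Witt space of odd dimension, for example a closed oriented PL manifold. Let $E$ be any flat bundle, and let $g,h$ be piecewise smooth. Then $\widetilde Z$ extends holomorphically to $\operatorname{Re}z>-1/6$, and*
$$\|\cdot\|_{RS}=\|\cdot\|_{PR}\quad\text{on }\lambda(E).$$

In particular, the left side is independent of $g$ and $h$, and the right side is invariant under subdivision. Theorem A follows from a formula of Bismut–Zhang type that needs no orientation, parity or Witt condition.

**Theorem B.** *Let $X$ be any pseudomanifold, $E$ any flat bundle, and $g,h$ piecewise smooth. Then $\widetilde Z$ extends holomorphically to $\operatorname{Re}z>-1/6$. Let $\Delta_\sigma$ be the untwisted Laplacian of $U_\sigma$. For every Lipschitz function $\varphi$ on $\overline U_\sigma$, the limit*
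$$\mathbf e_\sigma(\varphi)=\lim_{t\to0}\operatorname{Str}(\varphi e^{-t^2\Delta_\sigma})$$
*exists. For every choice of $(h_\sigma)$,*
$$\log\frac{\|\cdot\|_{RS}^2}{\|\cdot\|_{R,(h_\sigma)}^2}=\sum_\sigma\epsilon_\sigma\,\mathbf e_\sigma\big(\log\det(h_\sigma^{-1}h)\big).\tag{3}$$
*In particular, if $h$ induces a parallel metric on $\det E$, then $\|\cdot\|_{RS}=\|\cdot\|_R$.*

**Theorem C.** *Let $X$ be any pseudomanifold and let $h$ be parallel. Let $g$ be any measurable metric on $X^\circ$ uniformly equivalent to the equilateral one. Then $\widetilde Z$ is entire and $\|\cdot\|_{RS}=\|\cdot\|_R$.*

Suppose $X$ is a PL manifold as in Theorem A, and $Z_{\mathbb C}$ continues meromorphically and is regular at $0$. Theorem A then says that the unreduced metrics on $\det H(X;E)$ satisfy
$$\|\cdot\|^{RS}=c(X,g)^{\operatorname{rank}E}\,\|\cdot\|^{PR},\tag{4}$$
with one constant for all $E$ and $h$. For smooth metrics on smooth manifolds, $c=1$ by the Cheeger–Müller theorem for the trivial line bundle, and (4) is Farber's theorem. In §7 we find a piecewise flat $3$-sphere with $c=1/4$. So the normalization cannot be dropped.

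We do not compute $c(X,g)$ in general. We also require $E$ to be defined on all of $X$, so the bundles of [ARS], which are acyclic on the links, are not covered.

**Method.** We multiply the Čech differential of the Čech–de Rham complex by a parameter $s$. At $s=0$ the complex splits into those of $X$ and of its stars, and for large $s$ its torsion disappears. The main estimate, Proposition 6, shows that the variation in $s$ depends asymptotically only on the rank of $E$.

The deformation is in the spirit of the gluing arguments of Vishik [V] and Lesch [Le]. The counting of Clifford variables goes back to Patodi and Getzler and is central in [BZ]. The final duality argument is Farber's. The proofs of Theorems A–C use neither a smooth Cheeger–Müller theorem nor a heat kernel expansion.

## 2. The Čech complex and a Weyl bound

In this section $g$ need only be measurable and uniformly equivalent to the equilateral metric.

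Put $U_\emptyset=X$ and $\dim\emptyset=-1$, and set
$$B(E)=\bigoplus_{\rho\in K\cup\{\emptyset\}}\mathcal L(U_\rho;E).$$
Let $P=\dim\rho$ be the Čech degree. Grade $B(E)$ by $P$ plus the form degree. Let $J$ be the parity operator, so that $\operatorname{Str}T=\operatorname{Tr}JT$.

On $B(E)$ we write $d$ for $(-1)^P$ times the exterior derivative. The augmented Čech differential $\delta$ is bounded, acts pointwise, and anticommutes with $d$. For $s\ge0$ put
$$d_s=d+s\delta,\qquad D_s^E=d_s+d_s^*.$$
For $E=\mathbb C$ we write $D_s$.

Let $K_\nu$ be the $\nu$-fold edgewise subdivision of $K$ [EG], with $K_1=K$. It has $O(\nu^n)$ simplices and bounded valence. After dilation by $\nu$, its simplices have finitely many shapes.

**Lemma 1.** *Fix $c>0$ and form $B(E)$ from $K_\nu$. For $s\ge c\nu$ there is a domain-preserving operator $\kappa_s$ that strictly lowers $P$ and satisfies*
$$d_s\kappa_s+\kappa_sd_s=1,\qquad\|\kappa_s\|\le C/s,$$
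*with $C$ independent of $\nu$ and $s$. Consequently $|D_s^E|\ge s/(2C)$.*

*Proof.* Let $b_v$ be the barycentric coordinate of the vertex $v$. Put
$$(\kappa\omega)_{v_0\dots v_{p-1}}=\sum_vb_v\,\omega_{vv_0\dots v_{p-1}},$$
extending each term by zero. This preserves domains, as one sees by approximating $b_v$ by $(b_v-\varepsilon)_+$.

As usual, $\delta\kappa+\kappa\delta=1$. The operator $\kappa'=d\kappa+\kappa d$ is built from multiplication by the $db_v$. It has norm $O(\nu)$ and lowers $P$, so $(\kappa')^{n+2}=0$. Since $s+\kappa'=d_s\kappa+\kappa d_s$ commutes with $d_s$, we may take $\kappa_s=\kappa(s+\kappa')^{-1}$. The spectral bound follows from
$$\|\omega\|^2=\langle\kappa_s\omega,d_s^*\omega\rangle+\langle\kappa_sd_s\omega,\omega\rangle.\qquad\square$$

Thus $(B(E),d_s)$ is acyclic for $s>0$. The filtration of $(B(E),d_1)$ by $P$ gives a spectral sequence with first page $\bigoplus_\rho H(U_\rho;E)$ and limit zero.

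All these groups are finite-dimensional. This is clear for $n=1$. For $n\ge2$, a closed star is a cone on an $(n-1)$-dimensional pseudomanifold. So induction and (L2) apply to the stars, and the spectral sequence then applies to $X$.

Taking determinants through the pages gives an element
$$\xi_E\in\det H(X;E)^{-1}\otimes\bigotimes_\sigma\det H(U_\sigma;E)^{\epsilon_\sigma}.$$
This element is the isomorphism (1). The spectral sequence also shows that $\chi(X;E)=m\chi(X)$, where $\chi$ denotes the Euler characteristic of $H$.

**Lemma 2.** *The operator $d+d^*$ on $\mathcal L(X;E)$ has discrete spectrum, with at most $C(1+\mu)^n$ eigenvalues in $[-\mu,\mu]$. The constant is uniform over uniformly equivalent metrics.*

*Proof.* Form $B(E)$ from $K_\nu$, and let $B'$ be the subcomplex $P\ge0$. After dilation by $\nu$, each star is uniformly bi-Lipschitz to one of finitely many fixed stars. Their complexes have finite-dimensional cohomology, hence closed range. So at $s=0$ the operator $d_s+d_s^*$ of $B'$ has a kernel of dimension $O(\nu^n)$ and no other spectrum in $(-c_0\nu,c_0\nu)$.

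Take $s=c\nu$, with $c$ so small that $s\|\delta+\delta^*\|\le c_0\nu/4$. The spectral projection $F$ of this operator on $B'$ for the interval $[-c_0\nu/2,c_0\nu/2]$ has rank $O(\nu^n)$. Moreover $1-F=d_sH+Hd_s$ with $\|H\|=O(1/\nu)$.

Consider $\delta:\mathcal L(X;E)\to B'$ and $\pi=s\operatorname{pr}_\emptyset\kappa_s:B'\to\mathcal L(X;E)$. By Lemma 1 they are uniformly bounded, anticommute with the differentials, and satisfy $\pi\delta=1$. Hence on $\mathcal L(X;E)$,
$$1=\pi F\delta+dH'+H'd,\qquad H'=-\pi H\delta,\quad\|H'\|\le C/\nu.$$
Let $\omega$ lie in the spectral subspace for $[-\mu,\mu]$, and suppose $F\delta\omega=0$. Pairing the identity with $\omega$ gives $\|\omega\|^2\le2C\mu\nu^{-1}\|\omega\|^2$. For $\nu>2C\mu$, that subspace therefore has dimension at most $\operatorname{rank}F$. $\square$

## 3. Operator theory

### 3.1. Cutoff metrics

Let $\gamma$ be Euler's constant. For $t>0$ put
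$$\ell_t(\mu)=-\int_{t^2}^\infty e^{-u\mu}\frac{du}u\quad(\mu>0),\qquad\ell_t(0)=\gamma+\log t^2.$$
Then $\mu\ell_t'(\mu)=e^{-t^2\mu}$, and $\ell_t(\mu)-\log\mu\to\ell_t(0)$ as $\mu\to0$.

For a Hilbert complex with a polynomial bound on its eigenvalue counting function, define a norm on $\det H$ by
$$\log\|x\|_t^2=\log|x|_{L^2}^2+\sum_q(-1)^qq\operatorname{Tr}\ell_t(\Delta_q).\tag{5}$$
We use the same notation for the induced norms on tensor products, in particular on $\lambda(E)$. The next lemma is the usual Ray–Singer variation formula.

**Lemma 3.** *Let $\langle G_u\cdot,\cdot\rangle$ be a norm-smooth family of equivalent inner products, with $G_u$ preserving degrees. Put $\alpha=G_u^{-1}\partial_uG_u$. Then*
$$\partial_u\log\|x\|_t^2=\operatorname{Str}(\alpha e^{-t^2\Delta}).$$

*Proof.* The positive eigenvalues $\mu$ of $d^*d$ in degree $q$ are the squared singular values of the fixed bijection $\operatorname{Dom}d/\ker d\to\operatorname{im}d$. Its inverse is compact. The derivative of a squared quotient norm is $\langle\alpha\omega,\omega\rangle_u$, where $\omega$ is the representative of least norm.

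By min–max, each $\log\mu$ is Lipschitz in $u$, with derivative bounded by $2\|\alpha\|$. By first-order perturbation theory, the sum of $\partial_u\log\mu$ over an eigenspace $V$ is $\operatorname{Tr}(\alpha\Pi_{dV})-\operatorname{Tr}(\alpha\Pi_V)$, where $\Pi$ denotes orthogonal projection.

Each $\mu$ contributes $(-1)^{q+1}\ell_t(\mu)$ to (5). Summing gives the non-harmonic part of the supertrace, and the eigenvalue bound justifies termwise differentiation. The quotient norm formula, applied to cohomology, gives the harmonic part. $\square$

### 3.2. Perturbations

For self-adjoint $A$ put $\Lambda(A)=\|(A-i)^{-1}\|_{n+1}^{n+1}$, using the Schatten norm. For bounded self-adjoint $W$, the resolvent identity gives $\Lambda(A+W)\le(1+\|W\|)^{n+1}\Lambda(A)$. Lemma 2 therefore implies
$$\Lambda(tD_s^E)\le Ct^{-n}(1+ts)^{n+1}\qquad(0<t\le1).\tag{6}$$

From now on, $f(x)$ denotes $e^{-x^2}$ or $xe^{-x^2}$.

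**Lemma 4.** *Suppose $\Lambda(A),\Lambda(A')<\infty$. There are symmetric multilinear maps $f_j(A;W_1,\dots,W_j)$, equivariant under unitary conjugation, such that*
$$\|f_j(A;W_1,\dots,W_j)\|_1\le C_j\Lambda(A)\prod_a\|W_a\|,$$
$$\Big\|f(A+W)-\sum_{j\le k}f_j(A;W,\dots,W)\Big\|_1\le C_k\Lambda(A)\|W\|^{k+1}\qquad(\|W\|\le\tfrac12).$$
*Replacing $A$ by $A'$ changes $f_j$ in trace norm by at most*
$$C_j\big(\Lambda(A)+\Lambda(A')\big)\,\|(A-i)^{-1}-(A'-i)^{-1}\|\prod_a\|W_a\|.$$

*Proof.* For any $W$ with $\|W\|<1$, put $R_z=(A+W-z)^{-1}$. Write
$$f(A+W)=R_{3i}^{\,n+2}\,\phi(A+W),\qquad\phi(z)=(z-3i)^{n+2}f(z),$$
where $\phi(A+W)$ is the Cauchy integral along the lines $\operatorname{Im}z=\pm2$. This is holomorphic in $W$. By Hölder's inequality its trace norm is at most $C\Lambda(A)$. Cauchy's estimates and polarization give the first two claims.

With $V=W-z+i$ we have
$$R_z-R_z'=(1-R_zV)\big[(A-i)^{-1}-(A'-i)^{-1}\big](1-VR_z').$$
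Expand $f(A+W)-f(A'+W)$ as a telescoping sum. Each term has one difference, which we estimate in operator norm, and at least $n+1$ factors in the Schatten class. Cauchy's estimates give the last claim. $\square$

**Lemma 5.** *Let $d$ be closed and densely defined, with $d^2=0$. For bounded invertible $G$ put $D_G=GdG^{-1}+(GdG^{-1})^*$. Then $(D_G-i)^{-1}$ is norm-smooth in $G$. If $\|G-1\|\le1/2$, it differs from its value at $G=1$ by at most $C\|G-1\|$, with $C$ an absolute constant.*

*Proof.* The orthogonal projection onto the graph of $d$ is
$$(p_{ab})=\begin{pmatrix}(1+d^*d)^{-1}&d^*(1+dd^*)^{-1}\\ d(1+d^*d)^{-1}&1-(1+dd^*)^{-1}\end{pmatrix}.$$
Hence $(d+d^*-i)^{-1}=p_{12}+p_{21}+i(p_{11}-p_{22})$. The graph of $GdG^{-1}$ is the image of the graph of $d$ under $G\oplus G$. The projection onto such an image has both asserted properties. $\square$

### 3.3. Localization

We use finite propagation speed as in [CGT]. For each operator $A$ to which we apply it, Lipschitz functions $\varphi$ on the underlying polyhedron preserve the domain. The commutator $[A,\varphi]$ acts pointwise and has norm at most $C\operatorname{Lip}\varphi$. Gronwall's inequality gives
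$$\|e^{\varphi}e^{iuA}e^{-\varphi}\|\le e^{C|u|\operatorname{Lip}\varphi},$$
so $e^{iuA}$ has propagation speed at most $C$.

Suppose that two such operators $A_1,A_2$ agree, including their domains, on sections compactly supported in a common open set. This set may contain singular points. Let $\alpha$ be a bounded pointwise operator supported in it, at a distance from its complement that is bounded below. Then $e^{iuA_1}\alpha=e^{iuA_2}\alpha$ for $|u|\le c$.

Cut off the Fourier transform of $f$ smoothly inside $[-c/\tau,c/\tau]$. The discarded part of $f$ is $O(\tau^N(1+|x|)^{-N})$ for every $N$. Therefore, for $0<\tau\le1$,
$$|\operatorname{Str}\alpha f(\tau A_1)-\operatorname{Str}\alpha f(\tau A_2)|\le C_N\tau^N\|\alpha\|\big(\Lambda(\tau A_1)+\Lambda(\tau A_2)\big).\tag{7}$$

## 4. The local estimate

For a tangent vector $Y$ put
$$c(Y)=(-1)^P(Y^\flat\wedge-\iota_Y),\qquad\hat c(Y)=(-1)^P(Y^\flat\wedge+\iota_Y).$$
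These operators anticommute with $\delta$ and $\delta^*$. For an orthonormal frame $(e_a)$, the operators $c_a=c(e_a)$ and $\hat c_a=\hat c(e_a)$ mutually anticommute, with $c_a^2=-1$ and $\hat c_a^2=1$. Inside an $n$-simplex,
$$D_s=\sum_ac_a\nabla_{e_a}+s(\delta+\delta^*).$$

Fix $\eta=1/(4n+4)$.

**Proposition 6.** *Let $g,h$ be piecewise smooth. Let $\alpha=(\alpha_\rho)$ be bounded measurable sections of $\operatorname{End}E$, and $Y=(Y_\rho)$ bounded measurable vector fields, on the sets $U_\rho$. For small $t$ and $0\le s\le t^{-1-\eta}$,*
$$\big|\operatorname{Str}(\alpha e^{-t^2(D_s^E)^2})-\operatorname{Str}((\operatorname{tr}\alpha)e^{-t^2D_s^2})\big|\le C\|\alpha\|_\infty t^{1/2},\tag{8}$$
$$\big|\operatorname{Str}(c(Y)\,tD_s\,e^{-t^2D_s^2})\big|\le C\|Y\|_\infty t^{-1/2}.\tag{9}$$
*The constant is uniform when $h$ varies in a compact smooth family.*

*Proof.* Assume $\|\alpha\|_\infty,\|Y\|_\infty\le1$.

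**Step 1: boxes.** Let $o$ lie in an open $k$-simplex $\sigma$. Barycentric coordinates identify $U_\sigma$ with an open subset of $\mathbb R^k\times\mathcal C$, where $\mathcal C$ is the infinite cone on the link of $\sigma$. Write points as $z=(x,y)$, with $o$ as the origin, and let $|y|$ be the sum of the link coordinates. In this chart each $U_\rho$ is cut out by a product $\mathbb R^k\times\mathcal C_\rho$, where $\mathcal C_\rho$ is an open subcone, possibly empty.

Let $g_0$ be the metric obtained by freezing $g$ at $o$ on each cell. The $g_0$-orthogonal projections of the cells onto $\mathbb R^k$ agree on common faces. So after a piecewise linear change of $x$, we may assume that $g_0$ is the orthogonal product of $\sum dx_l^2$ and a metric on $\mathcal C$. These changes and their inverses are bounded uniformly in $o$. Put
$$Q(a)=\{|x|_\infty<a,\ |y|<a\}.$$

Set $\varrho=t^{1-\eta}$. We claim that $X$ is covered by boxes $Q(r)$ with $r\asymp\varrho$ and $Q(4r)\subset U_\sigma$, of which $O(\varrho^{-k})$ are centered on $k$-simplices.

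Fix a large number $L$. A point of $X$ has at most $n$ positive barycentric coordinates smaller than $1/(n+1)$. So for some $j\in\{0,\dots,n\}$, none of its coordinates lies in $(L^{2j}\varrho,L^{2j+2}\varrho]$. Put $r=L^{2j+1}\varrho$, and let $\sigma$ be spanned by the vertices whose coordinate exceeds $Lr$.

The point is within $O(r/L)$ of the subset of $\sigma$ where all coordinates are at least $Lr$. For each pair $(\sigma,j)$, take as centers an $(r/L)$-net of this subset. For $L$ large, these boxes prove the claim.

Using a measurable partition subordinate to this cover, we may treat one box at a time. So assume that $\alpha$ and $Y$ are supported in one box $Q(r)$. All bounds below are uniform over the boxes.

**Step 2: a compact model.** Let
$$M=(\mathbb R/8\mathbb Z)^k\times\{y\in\mathcal C:|y|<4\},$$
with open subsets $M_\rho$ defined by the $\mathcal C_\rho$. Up to codimension two, their regular parts are those of finitely many fixed pseudomanifolds. So Lemma 2 applies to them.

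Choose a smooth cutoff $\psi(x,|y|)$ equal to $1$ on $Q(2)$ and supported in $Q(3)$. Put
$$g_r(z)=g_0+\psi(z)\big(g(rz)-g_0\big).$$
Let $A$ and $A_0$ be the operators $D_{rs}$ of $(M,\{M_\rho\})$ for the metrics $g_r$ and $g_0$. Over $Q(2)$, dilation identifies $tD_s$ with $\tau A$, where $\tau=t/r\asymp t^\eta$.

We now choose a frame. Apply Gram–Schmidt for $g_r$ to $\partial_{x_1},\dots,\partial_{x_k}$. The resulting fields $e_1',\dots,e_k'$ have continuous, piecewise smooth coefficients and are tangent to every face. By the Gauss formula, the forms $\theta_{ij}=g_r(\nabla e_i',e_j')$ are compatible on faces. Hence $\vartheta_{ij}(z)=\theta_{ij}|_0(z)$ is a continuous, piecewise linear, skew-symmetric matrix. Put
$$e_i=\sum_{j\le k}\exp(-\psi\vartheta)_{ij}\,e_j'\qquad(i\le k).$$

On each top cell, complete the $\partial_{x_i}$ to a constant $g_0$-orthonormal frame. Apply Gram–Schmidt to the added vectors to complete $(e_i)$ to a $g_r$-orthonormal frame $e_1,\dots,e_n$.

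The coefficients $\Gamma_{abc}=g_r(\nabla_{e_a}e_b,e_c)$ are $O(r)$ on $M$. On $Q(2)$ they equal $r\Gamma^o_{abc}(rz)$, where $\Gamma^o$ is independent of $r$ and has uniformly bounded derivatives on each cell. By the choice of $\vartheta$,
$$\Gamma^o_{aij}(0)=0\qquad(i,j\le k).\tag{10}$$

Match the two frames and multiply by the square root of the ratio of volume densities. This gives a pointwise operator $G=1+O(r)$ that maps the $L^2$ space of $g_r$ unitarily onto that of $g_0$. We use it to put $A$ and $A_0$ on the same space. There $c_a$ and $\hat c_a$ are constant on each cell. Lemma 5, applied to $\tau d_{rs}$, gives
$$\|(\tau A-i)^{-1}-(\tau A_0-i)^{-1}\|=O(r),\tag{11}$$
uniformly in $s$.

**Step 3: tangential Clifford variables preserve the domain.** We claim that for $i\le k$, the operator $\hat c_i$ preserves $\operatorname{Dom}A$, and
$$A\hat c_i+\hat c_iA=\sum_{a,b}\Gamma_{aib}\,c_a\hat c_b.\tag{12}$$

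Let $\mathcal S$ be the space of smooth vectors in $L^2$ for the translation action of the torus. Translations commute with $d_{rs}$, and the translates of $G$ form a norm-smooth family. By Lemma 5, $(A-i)^{-1}$ preserves $\mathcal S$. Hence $\mathcal S\cap\operatorname{Dom}A$ is a core for $A$.

Take $\omega$ in this core, and work with the metric $g_r$ on one summand. Let $v=\partial_{x_l}$. The form $v^\flat$ is piecewise smooth and compatible on faces. By (L1), $v^\flat\wedge$ preserves $\operatorname{Dom}d$ with bounded anticommutator. Taking adjoints, $\iota_v$ preserves $\operatorname{Dom}d^*$.

Cartan's formula $d\iota_v\omega=\partial_{x_l}\omega-\iota_vd\omega$ holds distributionally, so $\iota_v\omega\in\operatorname{Dom}d$. The space $\mathcal S\cap\operatorname{Dom}d$ is a core for $d$, by convolution along the torus. For $\zeta$ in it,
$$\langle v^\flat\wedge\omega,d\zeta\rangle=\langle\partial_{x_l}^*\omega-v^\flat\wedge d^*\omega,\zeta\rangle .$$
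Here $\partial_{x_l}^*+\partial_{x_l}$ is bounded, because $g_r$ is smooth in $x$. So $v^\flat\wedge\omega\in\operatorname{Dom}d^*$.

Thus $\hat c(v)\omega\in\operatorname{Dom}A$. Multiplying by Lipschitz coefficients gives $\hat c_i\omega\in\operatorname{Dom}A$. On the open top cells, which have full measure, (12) is the usual identity of differential operators. Its right side is bounded, so the claim extends from the core to $\operatorname{Dom}A$.

Now put
$$W_g=-\frac12\sum_a\ \sum_{i\le k,\ b>i}\Gamma_{aib}\,c_a\hat c_i\hat c_b,\qquad A'=A-W_g.$$
The operator $W_g$ is odd, self-adjoint and $O(r)$. Its anticommutator with $\hat c_i$ is the right side of (12). Hence **$A'$ anticommutes with $\hat c_1,\dots,\hat c_k$**. So does $A_0$, by the same argument with $\Gamma=0$.

Estimate (11) also holds with $A'$ in place of $A$. As in (6), $\Lambda(\tau A')$ and $\Lambda(\tau A_0)$ are bounded by
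$$C\tau^{-n}(1+ts)^{n+1}\le\Lambda_*:=C't^{-(2n+1)\eta}.$$

**Step 4: the perturbation terms.** Choose a parallel frame of $E$ over $U_\sigma$. Multiplication by the matrix $h^{1/2}$ is a unitary trivialization. It adds the connection form $\beta=-d(h^{1/2})h^{-1/2}$ to $d$. So over $Q(2)$ the operator $tD_s^E$ becomes $\tau(A'+W_g+W_h)$, where
$$W_h=\sum_a\big(c_a\otimes\beta_a^-+\hat c_a\otimes\beta_a^+\big).$$
Here $\beta_a^+$ and $\beta_a^-$ are the Hermitian and skew-Hermitian parts of the rescaled $\beta(e_a)$. Like $\Gamma$, they are $r$ times a piecewise smooth function of $rz$.

By Taylor's formula and (10), $W_g+W_h$ is a finite sum of terms of the following types on $Q(2)$. In the table $i,j\le k<b$ and $a$ is arbitrary. "Constant" and "linear" are meant on each cell.

| Type | Source | Clifford monomial | Coefficient |
|---|---|---|---|
| 0 | $W_h$ | $c_a$ or $\hat c_b$ | $O(r)$ |
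| I | $W_h$ | $\hat c_i$ | $r\cdot\text{constant}+O(r^2)$ |
| II | $W_g$ | $c_a\hat c_i\hat c_b$ | $r\cdot\text{constant}+O(r^2)$ |
| III | $W_g$ | $c_a\hat c_i\hat c_j$ | $r^2\cdot\text{linear}+O(r^3)$ |

Extend each coefficient from $Q(2)$ to $M$ by its displayed leading part, taking $x_l\in[-4,4)$. Extend the coefficients of type 0 by zero. Call the resulting bounded self-adjoint operators $\widetilde W_g$ and $\widetilde W_h$. The table now holds on all of $M$.

By (6) and (7), we may replace $tD_s^E$ by $\tau(A'+\widetilde W_g+\widetilde W_h)$, and $tD_s$ by $\tau(A'+\widetilde W_g)$. The errors are $O(t^N)$ for every $N$. We regard $A'+\widetilde W_g$ as also acting on $\mathbb C^m$-valued forms. The difference in (8) becomes
$$\operatorname{Str}\alpha\Big[f\big(\tau(A'+\widetilde W_g+\widetilde W_h)\big)-f\big(\tau(A'+\widetilde W_g)\big)\Big],\qquad f(x)=e^{-x^2}.\tag{13}$$

**Step 5: counting the $\hat c_i$.** Expand about $\tau A'$ to order $k$, using Lemma 4. The remainder is $O(\Lambda_*r^{k+1})$. The other terms have the form
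$$\operatorname{Str}\big(\alpha f_j(\tau A';\tau W_1,\dots,\tau W_j)\big),\tag{14}$$
where each $W_a$ is a term from the table.

For $i\le k$, the odd unitary $\hat c_iJ$ commutes with $A'$, with $\alpha$, and with every Clifford generator except $\hat c_i$. An operator commuting with an odd unitary has supertrace zero. Hence (14) vanishes unless each of $\hat c_1,\dots,\hat c_k$ occurs among $W_1,\dots,W_j$.

By the table, every surviving term is $O(\Lambda_*r^k)$. The same argument applies with $c(Y)$ in place of $\alpha$ and $f(x)=xe^{-x^2}$. Summing over the boxes bounds the left side of (9) by $C\Lambda_*\le Ct^{-1/2}$. This proves (9).

In (13), the terms that do not involve $\widetilde W_h$ cancel. A surviving term is $O(\Lambda_*r^{k+1})$ if it contains a factor of type 0 or a repeated $\hat c_i$ with $i\le k$. It remains to treat the terms in which each of $\hat c_1,\dots,\hat c_k$ occurs exactly once, no factor has type 0, and at least one factor has type I. There are no such terms when $k=0$.

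**Step 6: a reflection.** In such a term, replace $A'$ by $A_0$ and each coefficient by its leading part. By Lemma 4 and (11), the error is $O(\Lambda_*r^{k+1})$. Split each linear coefficient into multiples of the individual $x_l$ and a function of $y$.

Say that a factor *uses* the index $l\le k$ if it contains $x_l$ or $c_l$. Factors of types I, II and III use at most $0$, $1$ and $2$ indices respectively. They contain $1$, $1$ and $2$ of the operators $\hat c_1,\dots,\hat c_k$ respectively. Since type I occurs, at most $k-1$ indices are used. Let $l$ be an unused index.

Write the term as $\operatorname{Str}(\alpha T)$, with $T$ of trace class. Then $T$ commutes with translations in $x_l$. Hence $\operatorname{Str}(\alpha T)=\operatorname{Str}(\bar\alpha T)$, where $\bar\alpha$ is the average of $\alpha$ over $x_l$.

Let $R_l$ be pullback by the reflection $x_l\mapsto-x_l$. This reflection is an isometry of $g_0$ preserving each $M_\rho$, so $R_l$ commutes with $A_0$. It anticommutes with $c_l$ and $\hat c_l$, and commutes with the other generators.

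The odd unitary $\hat c_lJR_l$ therefore commutes with $A_0$, with all $\hat c_a$, with all $c_a$ for $a\ne l$, and with coefficients independent of $x_l$. So it commutes with $\bar\alpha T$, and $\operatorname{Str}(\bar\alpha T)=0$.

Thus (13) is $O(\Lambda_*r^{k+1})$. Summing over the boxes gives
$$O(\Lambda_*\varrho)=O(t^{1-(2n+2)\eta})=O(t^{1/2}),$$
which proves (8). $\square$

## 5. Gluing

**Proposition 7.** *For piecewise smooth $g$ and $h$, as $t\to0$,*
$$\log\|\xi_E\otimes\xi_{\mathbb C}^{-m}\|_t^2=O(t^{1/3}).$$
*Here the norm is the tensor product of the norms (5) for $X$ and its stars.*

*Proof.* For $s>0$ the complex $(B(E),d_s)$ is acyclic, so its determinant line is $\mathbb C$. Put $\Phi_E(s,t)=\log\|1\|_t^2$ for this complex, and $\widetilde\Phi=\Phi_E-m\Phi_{\mathbb C}$.

*Large $s$.* Take $s_1=t^{-1-\eta}$. Lemma 1 gives $t|D_{s_1}^E|\ge ct^{-\eta}$. Since $|\ell_t(\mu)|\le e^{-t^2\mu}$ for $t^2\mu\ge1$, (6) gives
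$$\widetilde\Phi(s_1,t)=O(t^N)\quad\text{for every }N.\tag{15}$$

*Variation.* We have $d_s=s^Pd_1s^{-P}$. So varying $s$ amounts to giving $(B(E),d_1)$ the inner product $\langle s^{2P}\cdot,\cdot\rangle$. Lemma 3 gives
$$s\,\partial_s\Phi_E=2\operatorname{Str}(Pe^{-t^2(D_s^E)^2}).$$
By (8) with $\alpha=P$, we get $|s\,\partial_s\widetilde\Phi|\le Ct^{1/2}$ for $s\le s_1$.

Let $\mathcal H=\ker D_0^E$. At $s=0$ the operator $P$ commutes with $D_0^E$, so the last supertrace equals $a_E:=\operatorname{Str}(P|_{\mathcal H})$. Since $\chi(U_\rho;E)=m\chi(U_\rho)$ for all $\rho$, including $\emptyset$, we have $a_E=ma_{\mathbb C}$. Lemma 4 with $k=0$ now gives $|s\,\partial_s\widetilde\Phi|\le Cst^{-n}$ for $s\le1$.

Use this second bound for $s\le t^{n+1}$ and the first bound for larger $s$. Together with (15), this gives
$$\lim_{s\to0}\widetilde\Phi(s,t)=O(t^{1/2}|\log t|).\tag{16}$$

*The limit $s\to0$.* Fix $t$. We identify the small eigenvalues with the spectral sequence, as in [F2] and [Mi].

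Let $H=d^*(D_0^E)^{-2}$ on $\mathcal H^\perp$ and $H=0$ on $\mathcal H$. Put
$$i_s=\sum_{j\ge0}(-sH\delta)^j\big|_{\mathcal H},\qquad\mathfrak d_s=s\,\Pi_{\mathcal H}\,\delta\,i_s.$$
The sum is finite because $H\delta$ raises $P$. By the homological perturbation lemma [Cr], $\mathfrak d_s^2=0$ and $i_s:(\mathcal H,\mathfrak d_s)\to(B(E),d_s)$ is a chain map. It preserves the filtration and induces the identity on first pages. So the two spectral sequences agree.

For a finite-dimensional filtered complex, the isomorphism from its determinant to that of its cohomology is, up to sign, the composite of those of the pages [Fr]. Hence the canonical element of $\det\mathcal H$ defined by the acyclic differential $\mathfrak d_1$ is $\xi_E$. Since $\mathfrak d_s=s^P\mathfrak d_1s^{-P}$, the element defined by $\mathfrak d_s$ is $s^{a_E}\xi_E$.

Let $\Pi_s$ be the spectral projection of $D_s^E$ for a small fixed interval symmetric about zero. For small $s$, the map $\Pi_si_s$ is a chain isomorphism from $(\mathcal H,\mathfrak d_s)$ onto $\operatorname{im}\Pi_s$. It converges to the inclusion of $\mathcal H$.

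In a finite-dimensional acyclic Hermitian complex, the canonical element has squared norm $\prod_q(\det\Delta_q)^{(-1)^qq}$. Therefore
$$\sum_q(-1)^qq\log\det(\Delta_q|\operatorname{im}\Pi_s)=2a_E\log s+\log|\xi_E|_{L^2}^2+o(1),$$
where $q$ is the total degree.

For these small eigenvalues, $\ell_t(\mu)-\log\mu\to\ell_t(0)$. The remaining part of (5) is continuous at $s=0$, by norm-resolvent continuity and (6).

Finally, pass from total degree to form degree in (5) at $s=0$. This changes the sum by $a_E\ell_t(0)$, since the nonzero eigenvalues cancel in each summand. Thus
$$\Phi_E(s,t)=2a_E\log s+a_E\ell_t(0)+\log\|\xi_E\|_t^2+o(1).$$
The first two terms cancel in $\widetilde\Phi$, and (16) proves the proposition. $\square$

## 6. Proofs of the theorems

### Proof of Theorem B

*Existence of $\mathbf e_\sigma$.* Apply Proposition 6 to the pseudomanifold $\overline U_\sigma$, with $s=0$ and with $\alpha,Y$ supported in the summand $\rho=\emptyset$. This gives (8) and (9) for the de Rham operators of $U_\sigma$.

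Let $D$ be the untwisted one. Since $[D,\varphi]=c(\nabla\varphi)$, cyclicity of the supertrace and (9) give
$$t\,\partial_t\operatorname{Str}(\varphi e^{-t^2D^2})=t\operatorname{Str}\big(c(\nabla\varphi)\,tD\,e^{-t^2D^2}\big)=O(t^{1/2}).$$
So $\mathbf e_\sigma(\varphi)$ exists, and the convergence has rate $O(t^{1/2})$.

*The stars.* Let $0\ne x\in\lambda(E)$ correspond under (2) to $\bigotimes x_\sigma^{\epsilon_\sigma}$. Here $x_\sigma$ lies in $(\det E_\sigma)^{\chi_\sigma}$, the reduced determinant line of $U_\sigma$. Proposition 7 says
$$\log\|x\|_t^2=\sum_\sigma\epsilon_\sigma\log\|x_\sigma\|_t^2+O(t^{1/3}).\tag{17}$$

With the parallel metric $h_\sigma$, the complex $\mathcal L(U_\sigma;E)$ is an orthogonal sum of $m$ untwisted complexes. The reduced cutoff norm of $x_\sigma$ is then exactly $|x_\sigma|_{h_\sigma}$.

Join $h_\sigma$ to $h$ by a linear path $h_u$, and apply Lemma 3 and (8) with $\alpha=h_u^{-1}\partial_uh_u$. Since $\int_0^1\operatorname{tr}\alpha\,du=\log\det(h_\sigma^{-1}h)$, we obtain
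$$\log\|x_\sigma\|_t^2=\log|x_\sigma|_{h_\sigma}^2+\mathbf e_\sigma\big(\log\det(h_\sigma^{-1}h)\big)+O(t^{1/2}).\tag{18}$$
By (17) and (18), $\log\|x\|_t^2$ converges with rate $O(t^{1/3})$ to the value that (3) asserts for $\log\|x\|_{RS}^2$.

*Zeta regularization.* Put $F(t^2)=\log\|x\|_t^2-\log|x|_{L^2}^2$. We have shown that $F(u)=F_0+O(u^{1/6})$ for some constant $F_0$. By (5),
$$\Theta(u):=uF'(u)=\sum_q(-1)^qq\big(\operatorname{Tr}e^{-u\Delta_q^E}-m\operatorname{Tr}e^{-u\Delta_q^{\mathbb C}}\big).$$
Let $b=\lim_{u\to\infty}\Theta(u)$. Then $F(1)=b\gamma-\int_1^\infty(\Theta-b)\,du/u$.

For large $\operatorname{Re}z$, the Mellin transform and an integration by parts give
$$\Gamma(z)\widetilde Z(z)=-\frac bz+F(1)-F_0-z\int_0^1u^{z-1}(F-F_0)\,du+\int_1^\infty u^{z-1}(\Theta-b)\,du.\tag{19}$$
Hence $\widetilde Z$ is holomorphic for $\operatorname{Re}z>-1/6$. Near zero the right side is $-b/z+b\gamma-F_0+O(z)$, and $1/\Gamma(z)=z+\gamma z^2+O(z^3)$. So $\widetilde Z'(0)=-F_0$. That is, $\|x\|_{RS}=\lim_{t\to0}\|x\|_t$, which proves (3).

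If $h$ induces a parallel metric on $\det E$, take for $h_\sigma$ the value of $h$ at the barycenter of $\sigma$. Then $\det(h_\sigma^{-1}h)=1$, which gives the last assertion. $\square$

### Proof of Theorem A

Apply (3) to $(E,h,h_\sigma)$ and to $(E^*,h^*,h_\sigma^*)$. The right sides are opposite, so
$$\|x\|_{RS}\,\|y\|_{RS}=\langle x\otimes y\rangle\qquad(x\in\lambda(E),\ y\in\lambda(E^*)).\tag{20}$$

The Hodge star, defined by $\langle a,b\rangle=\int a\wedge *b$, is an antilinear isometry $\mathcal L^q(X;E)\to\mathcal L^{n-q}(X;E^*)$. By the definition of the distributional derivative, the adjoint of $d_{\min}$ is $\pm*^{-1}d_{\max}*$. So by (L4), the star intertwines $\Delta_q^E$ with $\Delta_{n-q}^{E^*}$.

In particular, Poincaré duality identifies the $L^2$ metric on $H^q(X;E)$ with the dual of the $L^2$ metric on $H^{n-q}(X;E^*)$. Moreover $Z_{E^*}=Z_E$, because $n$ is odd and $\sum_q(-1)^q\operatorname{Tr}'\Delta_q^{-z}=0$. The same statements hold for the trivial bundle.

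Hence $\|\mathcal Dx\|_{RS}=\|x\|_{RS}$. Taking $y=\mathcal Dx$ in (20) gives $\|x\|_{RS}^2=\|x\|_{PR}^2$. $\square$

### Proof of Theorem C

Sections 2 and 3 apply to measurable $g$. Over each vertex star, a parallel orthonormal frame identifies $D_s^E$ with $m$ copies of $D_s$. Partition $X$ into finitely many measurable sets, each with closure in a vertex star. Then (6) and (7), with $\tau=t$, give (8) with error $O(t^N)$ for every $N$.

The proof of Proposition 7 used piecewise smoothness only through (8). Splitting its $s$-integral at $t^{n+N}$ now gives (17) with error $O(t^N)$ for every $N$.

Take $h_\sigma=h$. Then $\|x_\sigma\|_t=|x_\sigma|_{h_\sigma}$ exactly, so
$$\log\|x\|_t^2=\log\|x\|_R^2+O(t^N).$$
By (19), $\widetilde Z$ is entire and $\|x\|_{RS}=\|x\|_R$. $\square$

## 7. The normalization is necessary

Let $X$ be the double of the unit cube $[0,1]^3$ along its boundary. It is a PL $3$-sphere with a piecewise flat metric of volume $2$.

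The reflection exchanging the two cubes splits $\mathcal L(X)$ into invariant and anti-invariant parts. The Hodge star exchanges these parts, so they contribute equally to $Z_{\mathbb C}$.

The invariant part is the maximal complex of the cube, which is the third tensor power of the maximal complex of $[0,1]$. The interval has Euler characteristic $1$, and its eigenvalues on $1$-forms are $(\pi j)^2$ for $j\ge1$. Hence, with $\zeta$ the Riemann zeta function,
$$Z_{\mathbb C}(z)=-6\pi^{-2z}\zeta(2z),\qquad Z_{\mathbb C}'(0)=6\log2.$$

The integral generator $x=[1]\otimes[\tfrac12d\mathrm{vol}]^{-1}$ of $\det H(X)$ has $|x|_{L^2}^2=4$. Its unreduced Ray–Singer norm is therefore $(4\cdot2^{-6})^{1/2}=1/4$.

Its Reidemeister norm is $1$, since $H^*(S^3;\mathbb Z)$ has no torsion. By [F1, Proposition 4.8], its Poincaré–Reidemeister norm is also $1$. Thus $c(X,g)=1/4$ in (4), and the unreduced equality already fails for a piecewise flat metric on $S^3$.
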